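# The Weyl–Berry conjecture for star-shaped particles and domains with continuous boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** The modified Weyl–Berry conjecture predicts that the Dirichlet eigenvalue count of a fractal domain has a second term equal to a universal multiple of the Minkowski content of the boundary. It is known to fail in the plane, even for simply connected domains. We prove it for every planar domain that is star-shaped or has continuous boundary, and express the constant through the Riemann zeta function. The proof rests on a formula for the eigenvalue count with a power-saving remainder. The converse holds for all boundary dimensions other than $3/2$ if and only if the Riemann hypothesis is true. Planar Gaussian particles with power kernels obey the two-term law almost surely, with the exponent set by their Hausdorff dimension. For star-shaped domains in three or more dimensions the conjecture is false.

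## 1. Introduction

The vibrations of bodies with rough boundaries are of interest in acoustics, in wave scattering, and in the physics of porous media. Berry (1979) proposed that the correction to Weyl's law for such a body is governed by the Hausdorff dimension of its boundary. Brossard and Carmona (1986) refuted this and pointed to the Minkowski dimension instead. Lapidus (1991) proved the corresponding remainder bound and formulated a modified conjecture.

To state its planar form, let $\Omega\subset\mathbb R^2$ be bounded and open. Let $N(\lambda)$ be the number of eigenvalues of the Dirichlet Laplacian below $\lambda$, and put
$$V(\epsilon)=\left|\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)\le\epsilon\}\right|.$$
Given $D\in(1,2)$, the boundary is Minkowski measurable with content $M\in(0,\infty)$ if $V(\epsilon)\sim M\epsilon^{2-D}$ as $\epsilon\downarrow0$. The conjecture asserts that then
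$$N(\lambda)=\frac{|\Omega|}{4\pi}\,\lambda-c_D\,M\,\lambda^{D/2}+o(\lambda^{D/2}),\tag{1}$$
where $c_D>0$ depends on $D$ only.

Lapidus and Pomerance (1993) proved the analogue for subsets of the line, and Lapidus and Maier (1995) tied its converse to the Riemann hypothesis. In the plane, Fleckinger-Pellé and Vassiliev (1993) and Levitin and Vassiliev (1996) computed second terms for self-similar unions of simple shapes. Lapidus and Pomerance (1996) disproved (1) and left open the simply connected case, where counterexamples have now been given as well (Preprint, 2026).

The positive results closest to ours concern special geometries. Molchanov and Vainberg (1997) treated "cabbage type" domains, which carry a sequence of smooth cracks, and traced the relevance of the Minkowski dimension to their one-dimensional structure. Van den Berg and Lianantonakis (2001) treated horn-shaped regions. For general domains bounded by graphs, Netrusov and Safarov (2005) bounded the remainder but did not identify a second term. We know of no earlier proof of (1) for a class of domains defined by a qualitative condition on the boundary.

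In this paper we prove (1) for all star-shaped domains and for all domains whose boundary is locally the graph of a continuous function, with
$$c_D=2^{D-3}\,\pi^{1/2-D}\,(2-D)\,\big(-\zeta(D-1)\big)\,\frac{\Gamma(\frac{D+1}2)}{\Gamma(\frac D2+1)}.\tag{2}$$
As $D\downarrow1$ this tends to $1/(4\pi)$, the classical coefficient of the perimeter.

Our starting point is the particle model of Hansen et al. (2015). They encode a fractal body by its radial function, turn its surface into a graph by a change of coordinates, and tune its dimension by smoothing white noise with a power kernel. We use the same description for a spectral purpose. The cross-sections of the region under a graph are nested. The errors made by freezing them over short ranges of heights therefore telescope, however rough the graph may be. The power kernels then supply natural domains of every dimension $D\in(1,2)$ to which the result applies.

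Section 2 introduces the chord measure of a domain, and Section 3 expresses $N(\lambda)$ through it. In Section 4 we deduce (1) and study the converse. Section 5 treats Gaussian particles, with the proof placed in an appendix, and gives a counterexample in higher dimensions. Section 6 concludes.

## 2. Preliminaries

We call a bounded open set $\Omega\subset\mathbb R^2$ *admissible* if one of the following holds.

(a) Each boundary point has a rectangular neighbourhood in which, for suitable Cartesian coordinates, $\Omega$ is the region below the graph of a continuous function.

(b) $\Omega=\{re^{i\theta}:0\le r<\rho(\theta)\}$ for a positive radial function $\rho$, which need not be continuous.

Throughout, $D\in(1,2)$ and $s=D-1$. We write $C$ for constants that do not depend on $\lambda$ or on the small scales below.

We divide $\Omega$ into *patches*, each with coordinates $(x,y)$ and a weight $w(y)$.

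In case (a), the patches are the closed squares of a fixed grid that meet $\overline\Omega$. We take the grid so fine that each patch $P$ lies inside an open rectangle that is either as in (a) or contained in $\Omega$. We use the coordinates of that rectangle, and put $w=1$.

In case (b), we put $x=\theta\in\mathbb R/2\pi\mathbb Z$, $y=\log r$ and $w(y)=e^{2y}$. There is one patch, an annulus $P=\{y_0\le y\le y_0+2\pi m\}$ with $m$ an integer. It contains all of $\Omega$ except for a central disc whose closure lies in $\Omega$.

In both cases the Dirichlet integral is $\int|\nabla u|^2\,dx\,dy$, the area element is $w\,dx\,dy$, and true lengths are $\sqrt w$ times coordinate lengths. Moreover, on a neighbourhood of each patch the slices
$$S_y=\{x:(x,y)\in\Omega\}$$
decrease as $y$ increases.

A *chord* at height $y$ is a connected component of the section, at that height, of the part of $\Omega$ interior to a patch. In case (b) it may be a full circle. The *chord measure* on $(0,\infty)$ is
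$$\nu(B)=\sum_P\int\#\{\text{chords at height } y \text{ with true length in } B\}\,\sqrt{w(y)}\,dy.$$
We also write
$$n(\ell)=\nu((\ell,\infty)),\qquad U(h)=\int\min(\ell,h)\,\nu(d\ell)=\int_0^h n(\ell)\,d\ell.$$
The function $U$ is concave and bounded by $|\Omega|$.

**Lemma 1.** *If $\Omega$ is admissible, then $V(\epsilon)=U(2\epsilon)+O(\epsilon)$ as $\epsilon\downarrow0$.*

*Proof.* Let $E_h$ be the set of midpoints of closed arcs of true length $h$ that lie within chords. Summed over the patches, the area of $(\Omega\cap P)\setminus E_h$ is $U(h)+O(h)$, the error being due to full circles. We may ignore points within $C\epsilon$ of the boundary of a patch, as they have area $O(\epsilon)$.

If $z\in\Omega$ has distance more than $\epsilon$ from $\partial\Omega$, then $z\in E_{2\epsilon}$. Conversely, let $z^+$ be the point at true distance $\epsilon$ above $z$. The closed disc of radius $\epsilon$ about $z$ lies below the horizontal arc with midpoint $z^+$ and true length $h=2\epsilon(1+C\epsilon)$. As the slices are nested, this disc lies in $\Omega$ whenever $z^+\in E_h$.

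The map $z\mapsto z^+$ has Jacobian $1+O(\epsilon)$, so
$$U(2\epsilon)-C\epsilon\le V(\epsilon)\le U(h)+C\epsilon.$$
By concavity, $U(h)\le(1+C\epsilon)\,U(2\epsilon)$. ∎

In Sections 3 and 4 we assume that
$$V(\epsilon)=O(\epsilon^{2-D}).\tag{3}$$
Since $n(\ell)\le U(\ell)/\ell$, Lemma 1 then gives
$$n(\ell)\le C\ell^{-s},\qquad \ell>0.\tag{4}$$
Furthermore, Lemma 1 and the monotone density theorem (Bingham et al., 1987, Section 1.7) show that
$$V(\epsilon)\sim M\epsilon^{2-D}\quad\Longleftrightarrow\quad n(\ell)\sim2^{s-1}(1-s)\,M\,\ell^{-s}\qquad(\epsilon,\ell\downarrow0).\tag{5}$$

## 3. Eigenvalue counts

For $z>0$, let
$$\psi(z)=\frac z{4\pi}-\frac1\pi\sum_{k\ge1}\Big(1-\frac{\pi^2k^2}{z^2}\Big)_+^{1/2}.$$
This function is continuous. Comparing the sum with an integral gives $0\le\psi(z)\le\min\{z/(4\pi),1/\pi\}$.

The following theorem shows that the chord measure determines the eigenvalue count well beyond the order $\lambda^{D/2}$. Minkowski measurability is not required.

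**Theorem 1.** *Let $\Omega$ be admissible and satisfy (3). Then*
$$N(\lambda)=\frac{|\Omega|}{4\pi}\,\lambda-\sqrt\lambda\int\psi(\ell\sqrt\lambda)\,\nu(d\ell)+O(\lambda^{D/2-\delta}),\qquad \delta=\min\Big\{\frac{(D-1)^2}{2D},\frac1{4D}\Big\}.$$

We prepare the proof with an estimate for a single square. If $S\subset\mathbb R$ is bounded and open, with Dirichlet eigenvalues $\kappa_j^2$ and components of lengths $\ell_i$, put
$$F(\mu,S)=\frac1\pi\sum_j(\mu-\kappa_j^2)_+^{1/2}=\frac{\mu|S|}{4\pi}-\sqrt\mu\sum_i\psi(\ell_i\sqrt\mu).\tag{6}$$
Then $F$ increases with $\mu$ and with $S$, and $0\le F\le\mu|S|/(4\pi)$. Removing a point from $S$ changes $F$ by at most $\sqrt\mu$. For $\mu'>\mu$ we have
$$F(\mu',S)-F(\mu,S)\le(\mu'-\mu)|S|+\sqrt{\mu'-\mu}\;\#\{i:\ell_i>\pi/\sqrt{\mu'}\}.\tag{7}$$
Indeed, the function $\kappa\mapsto(\mu'-\kappa^2)_+^{1/2}-(\mu-\kappa^2)_+^{1/2}$ is unimodal on $[0,\infty)$, with maximum $\sqrt{\mu'-\mu}$ and integral $\pi(\mu'-\mu)/4$. Summing it over $\kappa=\pi k/\ell_i$ gives (7).

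The *index* of a quadratic form is the largest dimension of a subspace on which it is negative definite. Thus $N(\lambda)$ is the index of $\int_\Omega(|\nabla u|^2-\lambda u^2)$ on $C_c^\infty(\Omega)$.

Let $Q=I\times J$, with $J=[y_-,y_+]$, be a closed coordinate square in a patch, and consider the form
$$\int_Q(|\nabla u|^2-\lambda wu^2)\,dx\,dy.$$
Let $N^-(Q)$ be its index on $C_c^\infty(\Omega\cap\operatorname{int}Q)$, and $N^+(Q)$ its index on the restrictions to $Q$ of functions in $C_c^\infty(\Omega)$. Put
$$e(Q)=|S_{y_-}\cap I|+|I|\cdot\mathbf 1(\text{a lower corner of } Q \text{ lies in }\Omega).$$
In $F(\mu,S_y\cap I)$ the endpoints of $I$ are omitted.

**Lemma 2.** *If $|I|\ge\lambda^{-1/2}$, then*
$$\int_JF(\lambda w(y),S_{y_+}\cap I)\,dy-C\sqrt\lambda\,e(Q)\le N^-(Q)\le N^+(Q)\le\int_JF(\lambda w(y),S_{y_-}\cap I)\,dy+C\sqrt\lambda\,e(Q).$$

*Proof.* We first claim that the form $\int_J\big(v'^2+(\kappa^2-\lambda w)v^2\big)\,dy$, with Dirichlet or Neumann conditions, has index
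$$\frac1\pi\int_J(\lambda w(y)-\kappa^2)_+^{1/2}\,dy+O(1),\tag{8}$$
uniformly in $\kappa\ge0$, $\lambda$ and $J$.

For $w=1$ this is elementary. For $w=e^{2y}$, Sturm's theorems show that the index differs by $O(1)$ from the number of zeros in $J$ of the solution $y\mapsto J_\kappa(\sqrt\lambda\,e^y)$, where $J_\kappa$ is the Bessel function. Let $G=\pi^{-1}\int_0^z(t^2-\kappa^2)_+^{1/2}\,dt/t$. By Filonov et al. (2023, Section 3), for all $\kappa\ge0$ and $z>0$ the function $J_\kappa$ has at most $G+1/4$ positive zeros up to $z$, and $J_\kappa'$ has at least $G-1/4$ zeros in $[0,z]$. The zeros interlace, so the first number is $G+O(1)$. This proves (8).

As the slices are nested,
$$(S_{y_+}\cap I)\times J\subset\Omega\cap Q\subset(S_{y_-}\cap I)\times J.$$
Hence $N^-(Q)$ is at least the Dirichlet index of the smaller product. Likewise, $N^+(Q)$ is at most the index of the larger product, taken with Neumann conditions on $\partial Q$ and Dirichlet conditions elsewhere.

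In both problems we expand in the eigenfunctions of $-d^2/dx^2$ and apply (8) to each mode. Modes with $\kappa^2\ge\lambda\max_Jw$ contribute nothing, and there are at most $C\sqrt\lambda\,e(Q)$ others.

A Neumann condition at an end of $I$ occurs only if that lower corner lies in $\Omega$. It raises the one-dimensional counting function by at most one. So it raises the first sum in (6) by $O(\sqrt\lambda)$, and the integral of that sum over $J$ by $O(\sqrt\lambda\,|I|)$. ∎

*Proof of Theorem 1.* Let $\lambda$ be large, and choose $T$ of the form $2\pi2^{-k}$ with $\lambda^{-1/(2D)}\le T<2\lambda^{-1/(2D)}$. In particular, $T\ge\lambda^{-1/2}$.

In the coordinates of each patch, take a dyadic system of closed squares with sides $2\pi2^{-j}$, $j\ge2$. In case (b) we let $y=y_0$ be a grid line. The horizontal position of the system is fixed below. We select two kinds of squares.

- A *boundary square* has side $T$, lies in $P$, and meets both $\Omega$ and its complement.
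- An *interior square* is maximal among the dyadic squares in $\Omega\cap P$ whose side either equals $T$, or exceeds $T$ and is at most a quarter of their distance to $\partial P$.

The family $\mathcal Q$ of all these squares has disjoint interiors. It covers each set $\Omega\cap P$, except, in case (a), for points within $2T$ of $\partial P$. We refer to the uncovered set as the *seam*.

*Step 1: the total cost of cutting.* We show that the horizontal positions can be chosen so that
$$\sum_{Q\in\mathcal Q}e(Q)\le CT^{1-D}.\tag{9}$$
By maximality, an interior square of side $a$ lies within $Ca$ of $\partial\Omega\cup\partial P$. By (3) there are at most $Ca^{-D}$ of them. Summing $a^{1-D}$ over the dyadic values $a\ge T$ bounds their contribution as required.

Next let $A=\{z\in\Omega:\operatorname{dist}(z,\partial\Omega)\le CT\}$, so that $|A|\le CT^{2-D}$. For a boundary square, the set $(S_{y_-}\cap I)\times[y_--T,y_-]$ lies in $A$. Within a patch these sets overlap only in null sets. Hence $\sum|S_{y_-}\cap I|\le C|A|/T$.

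If a lower corner of a boundary square lies in $\Omega$, then the vertical segment of length $T$ below it lies in $A$. Each such segment is counted at most twice. Averaged over horizontal shifts in $[0,T)$, the total length of the vertical grid lines inside $A$ is at most $C|A|/T$. We choose a shift that does no worse than the average, and (9) follows.

*Step 2: bracketing.* In case (b), the Dirichlet and Neumann counts of the central disc $B$ are both $|B|\lambda/(4\pi)+O(\sqrt\lambda)$. In case (a) we put $|B|=0$. We claim that
$$\sum_{\mathcal Q}N^-(Q)-C\sqrt\lambda\le N(\lambda)-\frac{|B|\lambda}{4\pi}\le\sum_{\mathcal Q}N^+(Q)+C\sqrt\lambda+C\lambda T.\tag{10}$$
The lower bound, and the upper bound in case (b), are Dirichlet–Neumann bracketing.

In case (a) we use overlapping squares, as in Netrusov and Safarov (2005). Cover the seam by a family $\mathcal R$ of $O(1/T)$ squares of side $T$ from a single grid, all within $4T$ of the boundaries of the patches. Let $\mathcal Q'$ consist of the members of $\mathcal Q$ that meet one of them. These all have side $T$, so there are $O(1/T)$ of them. For $u\in C_c^\infty(\Omega)$,
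$$\int_\Omega(|\nabla u|^2-\lambda u^2)\ge\sum_{Q\in\mathcal Q\setminus\mathcal Q'}\int_Q(|\nabla u|^2-\lambda u^2)+\sum_{Q\in\mathcal Q'\cup\mathcal R}\int_Q\big(\tfrac12|\nabla u|^2-\lambda u^2\big).$$
Each form in the last sum has index $O(\lambda T^2)$ on $H^1(Q)$. The index is subadditive, so (10) follows.

*Step 3: freezing the slices.* Put
$$N_0(Q)=\int_JF(\lambda w(y),S_y\cap I)\,dy.$$
This lies between the two integrals in Lemma 2. Hence, with $\Delta(Q)$ denoting their difference,
$$|N^\pm(Q)-N_0(Q)|\le\Delta(Q)+C\sqrt\lambda\,e(Q).$$
For interior squares, $\Delta(Q)=0$.

As the slices are nested and the patch is a square or an annulus, the boundary squares in a column over $I$ fill a rectangle $I\times Y$. Write $g(y,y')=F(\lambda w(y),S_{y'}\cap I)$. This decreases in $y'$, and $0\le g\le C\lambda T$. Shifting the variable of integration, we obtain
$$\sum_{Q\subset I\times Y}\Delta(Q)\le\int_Y\big[g(y,y-T)-g(y,y+T)\big]\,dy\le\int_Y\big[g(y+T,y)-g(y-T,y)\big]\,dy+C\lambda T^2.$$
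The last integrand involves a single slice. By (7), it is at most $C\lambda T^2$ plus $C\sqrt{\lambda T}$ times the number of components of $S_y\cap I$ that are longer than $\lambda^{-1/2}/C$.

Such a component is either a whole chord, or it ends at a point of $\Omega$ on a vertical side of a boundary square. In the latter case the lower corner on that side lies in $\Omega$. Summing over the $O(1/T)$ columns, and using (4) and (9), we find that
$$\sum_{\mathcal Q}\Delta(Q)\le C\lambda T+C\sqrt{\lambda T}\,\big(n(\lambda^{-1/2}/C)+T^{1-D}\big)\le C\lambda T+C\sqrt T\,\lambda^{D/2}.\tag{11}$$

*Step 4: reassembling the chords.* Apply the last expression in (6), with $\mu=\lambda w(y)$, to the uncut chords at height $y$. Integrating over $y$ and summing over the patches gives exactly
$$\frac{|\Omega|-|B|}{4\pi}\,\lambda-\sqrt\lambda\int\psi(\ell\sqrt\lambda)\,\nu(d\ell).\tag{12}$$
We pass to $\sum_{\mathcal Q}N_0(Q)$ by cutting the chords at the vertical sides of the squares and discarding the pieces in the seam.

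Each cut costs $O(\sqrt\lambda)$. The parts of the vertical sides that lie in $\Omega$ have total length at most $2\sum e(Q)$. The seam has area $O(T)$, so its pieces contribute $O(\lambda T)$. Thus $\sum N_0(Q)$ differs from (12) by $O(\sqrt\lambda\,T^{1-D}+\lambda T)$.

Combining this with (9), (10) and (11), the total error is
$$O\big(\sqrt\lambda\,T^{1-D}+\lambda T+\sqrt T\,\lambda^{D/2}\big)=O\big(\lambda^{1-1/(2D)}+\lambda^{D/2-1/(4D)}\big)=O(\lambda^{D/2-\delta}).\qquad∎$$

## 4. Minkowski content

Theorem 1 reduces both the conjecture and its converse to questions about the measure $\nu$. The zeta function now enters as it does in the one-dimensional theory of Lapidus and Pomerance (1993) and Lapidus and Maier (1995).

For $0<\operatorname{Re}\omega<1$ we have
$$\tilde\psi(\omega):=\int_0^\infty\psi(z)\,z^{-\omega-1}\,dz=-\frac{\zeta(\omega)\,\Gamma(\frac\omega2)}{4\pi^{\omega+1/2}\,\Gamma(\frac{\omega+3}2)}.\tag{13}$$
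To verify this, note that $z/(4\pi)-\psi(z)$ vanishes on $(0,\pi]$. For $\operatorname{Re}\omega>1$, termwise integration gives
$$\frac{\pi^{-\omega}}{4(\omega-1)}-\int_\pi^\infty\psi(z)z^{-\omega-1}\,dz=\pi^{-1-\omega}\zeta(\omega)\int_0^1\sqrt{1-u^2}\,u^{\omega-1}\,du.$$
Both sides continue meromorphically to $\operatorname{Re}\omega>0$. For $\operatorname{Re}\omega<1$ the first term on the left equals $-\int_0^\pi\psi(z)z^{-\omega-1}\,dz$. Evaluating the beta integral yields (13). In particular, the constant (2) is
$$c_D=2^{s-1}s(1-s)\,\tilde\psi(s)>0.$$

Define $\nu_\lambda(B)=\lambda^{-s/2}\nu(\lambda^{-1/2}B)$. Then Theorem 1 implies that
$$\lambda^{-D/2}\Big(\frac{|\Omega|}{4\pi}\lambda-N(\lambda)\Big)=\int\psi\,d\nu_\lambda+o(1).\tag{14}$$
By (4), $\nu_\lambda((z,\infty))\le Cz^{-s}$ for all $\lambda$ and $z$. Hence the family $(\nu_\lambda)$ is relatively compact for vague convergence on $(0,\infty)$. Since $\psi(z)\le\min(z,1)$, the same bound shows that $\int\psi(tz)\,\nu_\lambda(dz)$ converges along any vaguely convergent sequence, for each $t>0$, to the integral against the limit.

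### 4.1. The direct problem

**Theorem 2.** *Let $\Omega$ be admissible, and let its boundary be Minkowski measurable with dimension $D\in(1,2)$ and content $M$. Then (1) holds with the constant (2).*

*Proof.* By (5), $\nu_\lambda$ converges vaguely to the measure with density $2^{s-1}s(1-s)Mz^{-s-1}$. So the right-hand side of (14) tends to $c_DM$. ∎

### 4.2. The inverse problem

We say that $\Omega$ *obeys a two-term law* with coefficient $\gamma>0$ if
$$N(\lambda)=\frac{|\Omega|}{4\pi}\lambda-\gamma\lambda^{D/2}+o(\lambda^{D/2}).$$
The next result carries the theorem of Lapidus and Maier (1995) from strings to planar drums.

**Theorem 3.** *Let $D\in(1,2)$.*

*(a) Suppose that $\zeta$ has no zero with real part $D-1$. If an admissible set satisfies (3) and obeys a two-term law with coefficient $\gamma$, then its boundary is Minkowski measurable with content $\gamma/c_D$.*

*(b) Suppose that $\zeta$ has a zero with real part $D-1$. Then some star-shaped Jordan domain satisfies (3) and obeys a two-term law, although its boundary is not Minkowski measurable.*

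*Consequently, the converse of Theorem 2, under (3), holds for every $D\ne3/2$ if and only if the Riemann hypothesis is true. It fails for $D=3/2$.*

*Proof.* (a) Let $\nu_\infty$ be a vague limit point of $\nu_\lambda$ as $\lambda\to\infty$. Since $\int\psi(tz)\,\nu_\lambda(dz)=t^s\int\psi\,d\nu_{t^2\lambda}$, relation (14) gives
$$\int\psi(tz)\,\nu_\infty(dz)=\gamma t^s,\qquad t>0.$$
Let $m$ be the image of $z^s\nu_\infty(dz)$ under $z\mapsto-\log z$. It gives uniformly bounded mass to intervals of length one. With $f(x)=e^{-sx}\psi(e^x)$, the identity above reads $f*m=\gamma$.

The function $f$ is integrable. Its Fourier transform $\tilde\psi(s+i\tau)$ has no real zero, by (13) and the hypothesis. By Wiener's theorem (Rudin, 1991, Chapter 9), a bounded continuous function $\beta$ with $f*\beta=0$ therefore vanishes. We apply this to
$$\beta=\varphi*m-\frac{\gamma}{\tilde\psi(s)}\int\varphi,\qquad\varphi\in C_c(\mathbb R).$$
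It follows that $m$ is $\gamma/\tilde\psi(s)$ times Lebesgue measure.

So the limit point is unique, and has density $\gamma z^{-s-1}/\tilde\psi(s)$. In view of the uniform tail bound, $\ell^sn(\ell)\to\gamma/(s\tilde\psi(s))$. Now apply (5).

(b) Let $\zeta(s+i\tau)=0$, so that $\tau\neq0$. Fix $\sigma\in(s,1)$ and put $p=\sigma-s$. Choose $\eta\in(0,1)$ so small that
$$\Theta(b)=Ab^{-\sigma}\big(1+\eta\cos(\tau\log b)\big)$$
is strictly decreasing, and define $b_j$ by $\Theta(b_j)=j$. For small $A>0$ we have $\sum b_j<2\pi$.

Place consecutive arcs of lengths $b_j$ on the circle. Let $\rho-1$ be a tent function of height $b_j^p$ on the $j$th arc, and zero elsewhere. Then $\rho$ is continuous, so $\Omega$ is a star-shaped Jordan domain.

At radius $1+t$, the $j$th tooth contributes a chord of true length $(1+t)\,b_j(1-t/b_j^p)$. Each tooth, and the unit disc, contributes finite mass to $\nu$. Only finitely many teeth are higher than a given $\eta'>0$. Therefore
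$$n_0(\ell)\le n(\ell)\le n_0\big(\ell/(1+\eta')\big)+O_{\eta'}(1),\qquad n_0(\ell)=\sum_j\big(b_j^p-\ell b_j^{p-1}\big)_+.$$
Since $\#\{j:b_j>b\}=\Theta(b)+O(1)$,
$$n_0(\ell)=\int_\ell^\infty\big(pb^{p-1}+(1-p)\ell b^{p-2}\big)\,\Theta(b)\,db+O(1).$$
Evaluating the integral, we conclude that
$$n(\ell)=A_1\ell^{-s}+\operatorname{Re}\big(A_2\ell^{-s-i\tau}\big)+o(\ell^{-s}),$$
where
$$A_1=\frac{A\sigma}{s(1+s)}>0,\qquad A_2=\frac{A\eta\,(\sigma+i\tau)}{(s+i\tau)(1+s+i\tau)}\neq0.$$
Thus (3) holds by Lemma 1, and Minkowski measurability fails by (5).

Every limit point of $\nu_\lambda$ has a tail of the form $A_1z^{-s}+\operatorname{Re}(A_2e^{i\alpha}z^{-s-i\tau})$ with $\alpha$ real. As $\tilde\psi(s+i\tau)=0$, the integral of $\psi$ against it equals $A_1s\tilde\psi(s)$, whatever the value of $\alpha$. By (14), $\Omega$ obeys a two-term law. ∎

## 5. Examples

We first apply Theorem 2 to the planar particles of Hansen et al. (2015). We then show that it has no analogue for star-shaped domains in higher dimensions.

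### 5.1. Gaussian particles

Let $L$ be centred Gaussian white noise on the circle, with variance $\sigma^2>0$ per unit length, and let $d$ denote angular distance. For $q\in(-\frac12,\frac12)$ and $\mu_X\in\mathbb R$, put
$$k(\theta)=\int_\theta^\pi t^{-q-1}\,dt,\qquad X(\theta)=\mu_X+\int k(d(\theta,v))\,L(dv).$$
For $q\ne0$, $k$ is a multiple of the power kernel $(\theta/\pi)^{-q}-1$. For $q=0$ it is logarithmic.

Given $c>0$, let $\Omega$ be the star-shaped domain with radial function $\rho=\max(X,c)$. The fractal index of $X$ is $2H$, where $H=\frac12-q$. On the event $\{\max X>c\}$, the boundary almost surely has Hausdorff dimension $D=2-H$ (Hansen et al., 2015, Section 5.3). Write
$$b^2=\sigma^2\int_{\mathbb R}\Big(\int_{|y|}^{|y-1|}t^{-q-1}\,dt\Big)^2dy,\qquad m_H=\mathbb E\max_{0\le t\le1}B_H(t),$$
where $B_H$ is standard fractional Brownian motion. Both constants are positive and finite.

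**Theorem 4.** *Almost surely on the event $\{\max X>c\}$, the boundary of $\Omega$ is Minkowski measurable with dimension $D=\frac32+q$ and content*
$$M=2^H\,b\,m_H\int_{\{X>c\}}X(\theta)^{1-H}\,d\theta.$$
*In particular, (1) holds with this value of $M$ and the constant (2).*

The proof is given in the Appendix. Berry's original exponent, half the Hausdorff dimension, is therefore correct for these particles throughout the range $1<D<2$. For $q=0$ we have $b=\pi\sigma$ and $m_{1/2}=\sqrt{2/\pi}$, so that $M=2\sqrt\pi\,\sigma\int_{\{X>c\}}\sqrt X\,d\theta$, while $c_{3/2}\approx0.081$.

### 5.2. Higher dimensions

In $\mathbb R^d$ the conjecture predicts a nonzero term of order $\lambda^{D/2}$ whenever $V(\epsilon)\sim M\epsilon^{d-D}$ with $d-1<D<d$. The following example adapts the device of removing a set of zero capacity, which was used by Lapidus and Pomerance (1996).

**Proposition 1.** *Let $d\ge3$ and $d-1<D<d$. Some bounded, open, star-shaped set in $\mathbb R^d$ has a Minkowski measurable boundary of dimension $D$, and yet its eigenvalue count differs from the Weyl term by $O(\lambda^{(d-1)/2}\log\lambda)$.*

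*Proof.* Put $H=d-D$ and $\phi_j=j^{-H/(1-H)}$. On $\mathbb S^{d-1}$, let $E_j$ be a finite $e^{-j}$-dense subset of the parallel at latitude $\phi_j$. Let $E_\infty$ be the equator, and let $E$ be the union of all these sets, which is closed.

Remove the set $\{ru:1\le r<2,\ u\in E\}$ from the open ball of radius $2$, to obtain $\Omega$. Define $\Omega'$ in the same way with $E_\infty$ in place of $E$.

The $\epsilon$-neighbourhood of $\{\phi_j\}$ has length asymptotic to a positive multiple of $\epsilon^H$, and it concentrates at $0$. The parallels with $j\le2\log(1/\epsilon)$ have neighbourhoods of total measure $O(\epsilon\log(1/\epsilon))$. In all other parallels, $E_j$ is $\epsilon^2$-dense. So the $\epsilon$-neighbourhood of $E$ has measure $v(\epsilon)\sim a\epsilon^H$ for some $a>0$, and
$$V(\epsilon)=\int_1^2v\big(\arcsin(\epsilon/r)\big)\,r^{d-1}\,dr+O(\epsilon)\sim a\,\epsilon^H\int_1^2r^{d-1-H}\,dr.$$

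On the other hand, $\Omega'\setminus\Omega$ is a countable union of segments, which has zero capacity for $d\ge3$. Hence $\Omega$ and $\Omega'$ have the same volume and the same spectrum. For $\Omega'$ we have $V(\epsilon)=O(\epsilon)$, and this implies the stated remainder bound (Safarov, 2001, equation (3.11)). ∎

## 6. Discussion

We have decided the modified Weyl–Berry conjecture for star-shaped domains. It is true in the plane and false in all higher dimensions. In the plane it also holds for every domain with continuous boundary. Given the counterexamples for simply connected domains, the geometric hypothesis cannot be weakened to a purely topological one of that kind.

The constant is universal because nested slices make a fractal boundary look like a family of parallel walls at the scale of the wavelength. Planar slices are unions of intervals, whose spectra depend on their lengths alone. In higher dimensions the shapes of the slices matter.

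We do not claim that the exponent $\delta$ in Theorem 1 is optimal. Nor have we treated Neumann conditions. There the monotonicity with respect to the domain, on which Lemma 2 depends, is lost, and Netrusov and Safarov (2005) show that even Weyl's law can fail for Hölder boundaries. The Neumann spectrum of a Gaussian particle is a natural subject for further work.

## Appendix A. Proof of Theorem 4

We first prove a strong law for the local drops of $X$,
$$\Delta_a(\theta)=\max_{0\le t\le a}\big(X(\theta)-X(\theta+t)\big),$$
and then convert it into asymptotics for $U$.

### A.1. A strong law for the drops

**Lemma 3.** *As $a\downarrow0$, we have $\mathbb E\Delta_a(\theta)\sim b\,m_H\,a^H$.*

*Proof.* We have
$$\mathbb E\big(X(t)-X(0)\big)^2=\sigma^2\int_{-\pi}^{\pi}\big(k(d(t,v))-k(d(0,v))\big)^2\,dv.$$
The range $|v|>\pi-t$ contributes $O(t^3)$. On the rest, substitute $v=ty$. The integrand becomes $t^{-2q}$ times the integrand that defines $b^2$, and so
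$$\mathbb E\big(X(t)-X(0)\big)^2\sim b^2t^{2H}.\tag{15}$$
In particular, $X$ has a continuous version, which we use.

On short intervals the increment variances of $X$ lie between those of $(1\pm\eta)\,bB_H$, for any given $\eta>0$. The Sudakov–Fernique inequality (Adler and Taylor, 2007, Section 2.2) states that larger increment variances give a larger expected maximum. Together with stationarity and the self-similarity of $B_H$, it proves the claim. ∎

**Lemma 4.** *For each arc $A$, almost surely,*
$$Y_a:=a^{-H}\int_A\Delta_a(\theta)\,d\theta\longrightarrow b\,m_H\,|A|\qquad(a\downarrow0).$$

*Proof.* Shift the white noise by a function $h\in L^2$. This adds $f(\theta)=\int k(d(\theta,v))\,h(v)\,dv$ to $X$.

Let $0\le t\le a$. We use the Cauchy–Schwarz inequality and (15) where $d(\theta,v)\le2a$, and the mean value theorem elsewhere. This gives
$$|f(\theta+t)-f(\theta)|\le Ca^H\Big(\int_{d(\theta,v)\le2a}h(v)^2\,dv\Big)^{1/2}+Ca\int_{d(\theta,v)>2a}d(\theta,v)^{H-3/2}\,|h(v)|\,dv.$$
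The right-hand side does not depend on $t$. Its integral over $\theta$ is at most
$$C\Big(a^{H+1/2}+a\int_{2a}^\pi t^{H-3/2}\,dt\Big)\|h\|_2\le Ca^{H+\eta}\|h\|_2,\qquad\eta=\tfrac12(1-H).$$
Hence the shift changes $Y_a$ by at most $Ca^\eta\|h\|_2$.

A functional with Lipschitz constant $K$ under such shifts deviates from its mean by more than $t$ with probability at most $2\exp(-t^2/(CK^2))$ (Bogachev, 1998, Section 4.5). Thus
$$\mathbb P\big(|Y_a-\mathbb EY_a|>a^{\eta/2}\big)\le2\exp(-a^{-\eta}/C).$$
By Lemma 3 and the Borel–Cantelli lemma, the claim holds along $a=1/j$. It extends to all $a\downarrow0$ because $\Delta_a$ increases with $a$. ∎

### A.2. The Minkowski content

Fix a realisation for which Lemma 4 holds for all dyadic arcs and $\{X=c\}$ has length zero. By Fubini's theorem, almost every realisation is of this kind.

Call a point $re^{i\theta}\in\Omega$ *lost* if
$$\min_{0\le t\le h/r}\rho(\theta+t)\le r.$$
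A chord of true length $\ell$ that is not a full circle loses a piece of length $\min(\ell,h)$. So the lost points have area $U(h)+O(h)$, and all of them have $r\ge c$.

Divide the circle into $2^j$ equal closed arcs, and let $h$ be small. There are three kinds of arc $A$.

If $X<c$ on $A$, then no point over $A$ is lost.

If $X>c$ on $A$, take any $r_1,r_2$ with $c<r_1<X<r_2$ on $A$. For $\theta\in A$ the lost radii lie in $(r_1,r_2)$. They form a set that contains $[X(\theta)-\Delta_{h/r_2}(\theta),X(\theta))$ and is contained in $[X(\theta)-\Delta_{h/r_1}(\theta),X(\theta))$. By Lemma 4, the lost area over $A$, divided by $h^H$, has all its limit points between
$$b\,m_H\,|A|\,r_1r_2^{-H}\qquad\text{and}\qquad b\,m_H\,|A|\,r_2r_1^{-H}.$$

If $A$ meets $\{X=c\}$, we use the fact that truncation does not increase the drops. The lost area over $A$ is then at most
$$(\max\rho)\int_A\Delta_{h/c}(\theta)\,d\theta\le C|A|\,h^H.$$
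As $j\to\infty$, the total length of these arcs tends to the length of the closed set $\{X=c\}$, which is zero.

We let $h\downarrow0$ and then $j\to\infty$. As $X$ is uniformly continuous,
$$h^{-H}U(h)\longrightarrow b\,m_H\int_{\{X>c\}}X(\theta)^{1-H}\,d\theta.$$
The limit is positive when $\max X>c$. Lemma 1 now gives $V(\epsilon)\sim M\epsilon^H$ with the stated value of $M$, and Theorem 2 yields (1). ∎
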